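# Ricci flow on a geometric three-manifold need not converge to its Thurston geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every principal circle bundle over a closed oriented surface of genus at least two we find an open set of metrics whose Ricci flows have diameter of order $\sqrt t\,\log t$. These flows have a blowdown limit that is an inhomogeneous, non-gradient expanding soliton. So the expected long-time behaviour fails for $H^2\times\mathbb R$ and $\widetilde{SL}_2$, the two Thurston geometries for which the question was open. We also prove two results for arbitrary immortal flows on closed three-manifolds: every two-dimensional blowdown limit is a hyperbolic orbifold of finite area, and the diameter is always $O(\sqrt t\,\log t)$.

## 1. Introduction

Let $G(t)$ be an immortal Ricci flow on a closed connected three-manifold $M$. We start it at $t=\frac12$ and put
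$$g(\tau)=\frac{G(t)}{2t},\qquad \tau=\tfrac12\log 2t,\qquad\text{so that}\qquad \partial_\tau g=-2\,\mathrm{Ric}-2g. \tag{1}$$
A *blowdown limit* is a pointed limit of $g(\tau_i+\cdot)$ with $\tau_i\to\infty$.

### Previous results

Baird and Danielo [BD] and Lott [L1] found the non-gradient expanding solitons on Nil and Sol. Lott [L2] then showed that homogeneous solitons govern the long-time behaviour under two hypotheses. If $|\mathrm{Rm}|=O(1/t)$ and $\operatorname{diam}G(t)=O(\sqrt t)$, then $M$ is geometric and the blowdown on the universal cover is a homogeneous expanding soliton.

Bamler [Ba] proved that the curvature hypothesis always holds. He also decomposed late time slices into hyperbolic pieces, collapsed Seifert pieces and long tubes, and he asked:

- **Question 1.6.** Can this decomposition be chosen to be the minimal geometric decomposition?
- **Question 1.7.** Is $\operatorname{diam}G(t)=O(\sqrt t)$ when $M$ is geometric?
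- **Question 1.8.** Do the bases of the Seifert pieces approach standard metrics, the natural candidates being hyperbolic?
- **Question 1.9.** Do the curvature bounds of the model geometries hold asymptotically? In particular, is $\mathrm{Ric}\ge-(\frac12+o(1))/t$?

The diameter bound is known for $H^3$ from Perelman's work. Lott [L3] recently proved it for $\mathbb R^3$, Nil and Sol. He suggests that it holds on every geometric manifold, and leaves $H^2\times\mathbb R$ and $\widetilde{SL}_2$ open. For warped products over a surface of higher genus, Lott and Šešum [LS] proved that the thick part of the base becomes hyperbolic, but obtained no diameter bound.

### New results

**Theorem A.** *Let $M$ be a principal circle bundle, with any Euler number, over a closed oriented surface $\Sigma$ of genus at least two. There is a nonempty $C^0$-open set $\mathcal U$ of smooth metrics on $M$ such that the Ricci flow starting from any metric in $\mathcal U$ is immortal and has the following properties.*

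1. *For large $t$ we have $c\sqrt t\log t\le\operatorname{diam}G(t)\le C\sqrt t\log t$, with $c>0$.*
2. *There are a point $p$ in the universal cover and a complete expanding soliton $\mathcal S$ on $\mathbb R^3$ such that every blowdown sequence of the lifted flow based at $p$ subconverges to the flow of $\mathcal S$. The soliton has bounded curvature, is not locally homogeneous, and is not gradient.*
3. *The smallest Ricci eigenvalue satisfies $\limsup_{t\to\infty}t\min_M\mathrm{Ric}_{G(t)}<-\frac12$.*

These manifolds have type $H^2\times\mathbb R$ if the Euler number is zero, and type $\widetilde{SL}_2$ otherwise. So Questions 1.7 and 1.9 have negative answers. Question 1.6 does too, since a decomposition without tubes would give diameter $O(\sqrt t)$. The flow cuts $M$ along a torus that the geometric decomposition does not need.

**Theorem B.** *Let $g(\tau)$ be any immortal solution of (1) on a closed orientable three-manifold. Suppose that $\tau_i\to\infty$ and that $(M,g(\tau_i),p_i)$ converges in the pointed Gromov–Hausdorff sense to a two-dimensional space $X$. Then $X$ is a complete orbifold of finite area and curvature $-1$. The flows on local covers subconverge to $g_{H^2}+e^{-2\tau}dz^2$.*

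This gives the hyperbolic limits proposed in Question 1.8, with no assumption on symmetry, diameter or the geometric decomposition of $M$.

**Theorem C.** *Every immortal Ricci flow on a closed connected three-manifold satisfies $\operatorname{diam}G(t)\le C\sqrt t\log t$ for large $t$.*

By Theorem A this rate is sharp, even on $\Sigma\times S^1$. We do not classify the one-dimensional blowdown limits. In particular, we do not prove that every blowdown limit is a soliton.

The mechanism behind Theorem A is as follows. Give the fibres slightly different lengths on the two sides of a thin separating collar in $\Sigma$. The logarithm of the fibre length solves a heat equation, which tends to equalize the two lengths. But its gradient makes the collar pinch at a power rate. The total flux through the collar is therefore small, and the lengths never equalize. The soliton that forms in the collar belongs to the doubly warped class considered in [BD, §4].

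The averaging in Step 1 below is a circle version of the scheme Lott uses for torus bundles in [L3]. The proof of Theorem B uses Lott's modification [L2] of the expander entropy of Feldman, Ilmanen and Ni [FIN].

## 2. Flows with a Killing field

All local elliptic and parabolic estimates are applied after lifting by the exponential map. Their constants therefore do not depend on the injectivity radius.

Suppose a solution of (1) has a nowhere vanishing, time-independent Killing field $V$. Let $h$ be the quotient metric, $K$ its Gauss curvature, and $\theta=V^\flat/|V|^2$. Define $u$ and $f$ by
$$|V|=\text{const}\cdot e^{u-\tau},\qquad |V|\,d\theta=f\,dA .$$
The horizontal and vertical parts of the Ricci tensor are
$$(K-\tfrac12f^2)h-\nabla^2u-du\otimes du\qquad\text{and}\qquad-\Delta u-|du|^2+\tfrac12f^2. \tag{2}$$
After pulling back by the flow of $-\nabla u$, equation (1) becomes the system (see [L2, §4])
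$$\begin{aligned}
\partial_\tau h&=-2(K+1)h+2\,du\otimes du+f^2h,\\
\partial_\tau u&=\Delta u-\tfrac12f^2,\\
\partial_\tau\theta&=-e^{-2u}d^*(e^{2u}d\theta).
\end{aligned}\tag{3}$$
Put $E=\int|du|^2dA$. From (3) we obtain
$$\partial_\tau dA=(-2K-2+|du|^2+f^2)\,dA, \tag{4}$$
$$\partial_\tau f=\Delta f+\big(2\Delta u+2K+1-2|du|^2-\tfrac32f^2\big)f, \tag{5}$$
$$E'=-\int\big(|du|^4+2(\Delta u)^2\big)+\int f^2\Delta u. \tag{6}$$
For $f=0$, identity (6) appears in [LS].

We also have $|\nabla V|^2=|V|^2(2|du|^2+\frac12f^2)$ and $\nabla^2V=\mathrm{Rm}*V$. This gives the following regularity statement.

**(R)** If $\mathrm{Rm}_g$ and all its derivatives are bounded, and $du$ and $f$ are bounded, then $K$, $du$, $f$ and all their derivatives are bounded.

## 3. Proof of Theorem A

Let $V$ generate the action of $\mathbb R/\mathbb Z$ on $M$. Fix an essential separating simple closed curve $\gamma\subset\Sigma$. Choose hyperbolic metrics $h_\varepsilon$ in which $\gamma$ is a geodesic of length $\varepsilon$, and which converge smoothly on compact subsets of $\Sigma\setminus\gamma$ to a cusped metric $h_*$ as $\varepsilon\to0$. For the hyperbolic geometry used here, see [Bu].

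Fix a smooth nondecreasing function $\zeta$ with $\zeta(s)=\pm\frac12$ for $\pm s\ge1$. Put $u_0=\delta\zeta(s)$, where $s$ is the signed $h_\varepsilon$-distance to $\gamma$. Let $\theta$ be a connection whose curvature is a constant multiple of the area form. Define
$$\bar g_0=h_\varepsilon+\varepsilon^2e^{2u_0}\theta^2,\qquad \mathcal U=\{g_0:\ |g_0-\bar g_0|_{\bar g_0}<\varepsilon\}.$$
We first choose $\delta$ small, and then choose $\varepsilon\le\delta^2$ small in terms of $\delta$. Constants $C$ and $c$ do not depend on $\delta$, $\varepsilon$ or $\tau$. We normalize $u$ by $|V|=\varepsilon e^{u-\tau}$.

### Step 1. An invariant approximation

We use two standard facts.

First, there is $\tau_0>0$ such that a solution $\bar g$ of (1) with $|\mathrm{Rm}|\le10$ initially exists for time $\tau_0$, with $|\mathrm{Rm}|\le20$ and with Shi's derivative bounds.

Second, suppose a smooth metric is $\eta$-close to $\bar g(0)$ in $C^0$, with $\eta$ small. Then its Ricci–DeTurck flow $\bar g+k$ with background $\bar g$ exists for the same time, and $|\nabla^jk|\le C_j\eta\,\tau^{-j/2}$ (see [Si], [BG]). If the curvature derivatives of $\bar g(0)$ are bounded and $k(0)\to0$ in every $C^j$, then $k\to0$ in every $C^j$ uniformly on the interval.

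Put $\eta_n=\varepsilon e^{-n\tau_0}$. Suppose that at time $n\tau_0$ the solution starting from $g_0\in\mathcal U$ is, after a diffeomorphism, $\eta_n$-close to an invariant metric $\bar g_n$ satisfying
$$|\mathrm{Rm}|\le10,\qquad |V|\le3\varepsilon. \tag{7}$$
For time $\tau_0$, run the invariant flow $\bar g_n(\tau)$ and the DeTurck flow $\bar g_n(\tau)+k$. Let $\bar k$ be the circle average of $k$.

Interpolation and $\nabla^2V=\mathrm{Rm}*V$ give $|V|+|\nabla V|\le C\varepsilon$. So at the end of the interval
$$|k-\bar k|\le\sup|\mathcal L_Vk|\le C\varepsilon\eta_n\le\tfrac12\eta_{n+1}.$$
Set $\bar g(\tau)=\bar g_n(\tau)+\chi(\tau-n\tau_0)\bar k$, where $\chi$ is a fixed smooth function that vanishes on $[0,\tau_0/2]$ and has $\chi(\tau_0)=1$. Let $\bar g_{n+1}$ be the final value of $\bar g$. The construction can be repeated as long as (7) holds.

It produces a continuous, piecewise smooth family of invariant metrics $\bar g(\tau)$ with three properties.

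- Each derivative of its curvature is uniformly bounded.
- It solves (1) up to an error $O(\varepsilon e^{-\tau})$ in every $C^j$.
- If it continues forever, then its difference from the gauged true solution tends to zero in every $C^j$, and so does the DeTurck vector field.

Let $(h,u,f)$ be the data of $\bar g$ in the gauge of (3).

### Step 2. Pointwise estimates

Consider a maximal time interval on which
$$|K+1|\le\tfrac1{10},\qquad|u|\le\delta,\qquad|du|+|\nabla^2u|+|f|+|df|\le\tfrac1{10}. \tag{8}$$
These bounds imply (7). By (R), equations (3) and (5) hold on this interval up to errors $O(\varepsilon e^{-\tau})$ in every $C^j$, where the error for $\theta$ is measured in $|V|\,\partial_\tau\theta$.

The coefficient of $f$ in (5) is at most $-\frac12$. The maximum principle and linear parabolic estimates give $\|f\|_{C^j}\le C_j\varepsilon e^{-\tau/2}$. The equation for $u$ then gives $|u|\le\frac\delta2+C\varepsilon$ and $\|u\|_{C^j}\le C_j\delta$.

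The function $\kappa=K+1$ vanishes initially and satisfies
$$\partial_\tau\kappa=\Delta\kappa+2K\kappa+\operatorname{div}\operatorname{div}(du\otimes du)-\Delta|du|^2-K|du|^2+O(\varepsilon e^{-\tau}). \tag{9}$$
Since $2K\le-1$, we get $\|\kappa\|_{C^j}\le C_j\delta^2$.

These estimates strictly improve (8). So they hold for all time, and the flow is immortal. Absorbing $f^2$ into the error, we have in every $C^j$
$$\partial_\tau h=-2\kappa h+2\,du\otimes du+O(\varepsilon e^{-\tau}),\qquad\partial_\tau u=\Delta u+O(\varepsilon e^{-\tau}). \tag{10}$$
By Gauss–Bonnet, the area of $h$ is bounded.

### Step 3. The two fibre lengths stay different

Fix compact connected smooth domains $\Sigma_\pm$ on the two sides of $\gamma$ whose complement is an open annulus $\mathcal A$ containing $\gamma$. Let $a_\pm(\tau)$ be the mean of $u$ over $(\Sigma_\pm,h_*)$. Consider a maximal time interval on which
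$$\tfrac12h_*\le h\le2h_*\ \text{ on }\Sigma_\pm,\qquad|a_\pm\mp\tfrac\delta2|\le\tfrac\delta{10}. \tag{11}$$
Put $Q=\int(|du|^4+2(\Delta u)^2)$.

**Claim.** On this interval, $E\le C\delta^{-2}Q$.

*Proof.* Let $\varphi$ be a Lipschitz function supported in an annulus slightly larger than $\mathcal A$, and lift it to the cyclic cover associated with $\gamma$. The gradient of the Busemann function of an endpoint of the axis of $\gamma$ descends to this cover. It is a unit field $Y$ with $\operatorname{div}Y\ge\sqrt{9/10}$, because $K\le-9/10$. Integrating $\operatorname{div}(\varphi^2Y)$ gives
$$\int\varphi^2\le5\int|d\varphi|^2. \tag{12}$$

Let $w=\min(|u-a_+|,|u-a_-|)$, so that $|dw|\le|du|$. The Poincaré inequality on $\Sigma_\pm$ gives $\int_{\Sigma_\pm}w^2\le CE$. Apply (12) to $w$ times a fixed cutoff that equals $1$ on $\mathcal A$. This gives $\int_\Sigma w^2\le CE$.

Choose a smooth function $\Phi$ with $|\Phi'|\le C$ and with $\Phi(v)=v-a_\pm$ for $|v-a_\pm|\le\delta/10$. Then $|\Phi(u)|\le Cw$ and $|1-\Phi'(u)|\le Cw/\delta$. Hence
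$$E=-\int\Phi(u)\,\Delta u+\int(1-\Phi'(u))|du|^2\le C\delta^{-1}\|w\|_{L^2}\,Q^{1/2}\le C\delta^{-1}E^{1/2}Q^{1/2}.\qquad\square$$

By (10), $E'\le-Q+C\varepsilon e^{-\tau}$. Also $E(0)\le C\varepsilon$, because $du_0$ is supported on a set of area $O(\varepsilon)$. With $\beta=c\delta^2$, the claim gives
$$E(\tau)+\int_\tau^{\tau+1}Q\le C\varepsilon e^{-\beta\tau},$$
where the integral is restricted to the interval under consideration.

Multiply (9) by $\kappa$ and integrate, moving both derivatives in the source terms onto $\kappa$. This gives
$$\Big(\int\kappa^2\Big)'\le-\int\kappa^2+CE+C\varepsilon e^{-\tau},\qquad\text{so}\qquad\int\kappa^2\le C\varepsilon e^{-\beta\tau}.$$

The functions $\kappa$ and $|du|$ are uniformly Lipschitz. So these $L^2$ bounds imply $|\kappa|+|du|\le C(\varepsilon e^{-\beta\tau})^{1/4}$ on $\Sigma_\pm$. Moreover $|a_\pm'|\le CQ^{1/2}+C\varepsilon e^{-\tau}$.

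The total variation in time of $h|_{\Sigma_\pm}$ and of $a_\pm$ is therefore at most $C\varepsilon^{1/4}/\beta$. For small $\varepsilon$ this strictly improves (11), which thus holds forever. We conclude that $E\to0$, and that $u$ converges uniformly on $\Sigma_\pm$ to constants $u_\pm$ with
$$D:=u_+-u_-\in[\tfrac45\delta,\tfrac65\delta].$$

### Step 4. The collar pinches

Write $h=e^{2\sigma}\hat h$ with $\hat h(\tau)$ hyperbolic, so that $\Delta_h\sigma+e^{-2\sigma}+K=0$. Apply the maximum principle and elliptic estimates to this equation and to its time derivative. They give
$$\|\sigma\|_{C^j}\le C_j\delta^2,\qquad|\partial_\tau\hat h|\le C\delta^2. \tag{13}$$
Let $\ell(\tau)$ be the length of the $\hat h$-geodesic $\gamma_\tau$ homotopic to $\gamma$.

By (11), the injectivity radius is bounded below on $\Sigma_\pm$. So for each small $r$, the $r$-thin part of $\hat h$ lies in $\mathcal A$. It is either empty or a single collar around $\gamma_\tau$.

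The components of the $r$-thick part have bounded diameter, because the area is bounded. On them $|du|\to0$ uniformly, because $E\to0$. Since $u_+\ne u_-$, the domains $\Sigma_\pm$ lie in different components for all large $\tau$. As $r$ is arbitrary, $\ell\to0$. Also, for fixed $r$, we have $u\to u_\pm$ uniformly on the two boundary circles of the collar.

Fix such an $r$. On the collar,
$$\hat h=\sec^2y\,(dy^2+\ell^2dx^2),\qquad x\in\mathbb R/\mathbb Z,$$
with $y>0$ on the side of $\Sigma_+$. Put $Z=\sqrt{\cos y}$. Then
$$\Delta_{\hat h}Z=\cos^2y\,Z_{yy}=-(\tfrac12\cos^2y+\tfrac14\sin^2y)Z\le-\tfrac14Z.$$

If $l$ is the length of the geodesic loop homotopic to $\gamma$ through a given point, then $\cos y=\sinh(\ell/2)/\sinh(l/2)$. So (13) gives $|\partial_\tau\log Z|\le C\delta^2$. It follows that $(\partial_\tau-\Delta_h)Z\ge Z/5$.

Let $\eta>0$, and take $\tau_1$ so large that $|u-u_\pm|\le\eta$ on the boundary circles for $\tau\ge\tau_1$. On $\{y=0\}$ we have $|u-u_\pm|\le2\delta$. For a suitable $C_1$ depending on $\tau_1$, the maximum principle on the half-collar $\{\pm y\ge0\}$ gives
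$$|u-u_\pm|\le\big(2\delta+C_1e^{-(\tau-\tau_1)/5}\big)Z+\eta+C\varepsilon(e^{-\tau_1}-e^{-\tau}).$$
Thus, as $\tau\to\infty$,
$$|u-u_\pm|\le2\delta Z+o(1)\qquad\text{on }\{\pm y\ge0\}. \tag{14}$$

### Step 5. The limit in the collar is unique and stationary

Let $\tau_i\to\infty$. Lift $(h,\hat h,u)(\tau_i+\cdot)$ to the universal cover of $\Sigma$, with base point on a lift of $\gamma_{\tau_i}$. Since $K<0$ there is no collapse. A subsequence converges to an exact solution of (3) with $f=0$, defined on the plane for all $\tau\in\mathbb R$.

The deck transformations along $\gamma$ converge to a one-parameter group that preserves this solution. At each time it acts by hyperbolic translations, with speed $\lambda(\tau)=\lim\ell(\tau_i+\tau)/\ell(\tau_i)>0$. So the limit has the form
$$h=e^{2\sigma(y,\tau)}\sec^2y\,(dy^2+\lambda^2dx^2),\qquad u=u(y,\tau),\qquad|y|<\tfrac\pi2,\quad x\in\mathbb R.$$
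Here the coordinate $y$ of a given point depends on time. Write
$$\partial_s=\cos y\,\partial_y,\qquad\Delta_0=\cos^2y\,\partial_y^2,\qquad q=e^{-\sigma}\partial_su.$$

By (3), $\log|\partial_x|$ changes at the rate $-\kappa$. The logarithm of the orthogonal length element changes at the rate $-\kappa+q^2$. So $dy/\lambda$ changes at the logarithmic rate $q^2$. Since $\int dy=\pi$ at all times, we get $\lambda'/\lambda=-m$, and points move with velocity $dy/d\tau=b$, where
$$m=\frac1\pi\int_{-\pi/2}^{\pi/2}q^2\,dy,\qquad b(y)=\int_{-\pi/2}^y(q^2-m)\,dy.$$
The function $b$ vanishes at both ends, so $|b|\le C\delta^2\cos y$.

Using $K=-e^{-2\sigma}(1+\Delta_0\sigma)$, the equations become
$$Lu=0,\qquad L\sigma=e^{-2\sigma}-1+m-b\tan y,\qquad\text{where }L=\partial_\tau+b\,\partial_y-e^{-2\sigma}\Delta_0. \tag{15}$$
In the coordinate $s\in\mathbb R$, the operator $L$ is uniformly parabolic with bounded coefficients, and $LZ\ge Z/5$. By (14) and interior estimates,
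$$|u-u_\pm|\le2\delta Z\ \text{ on }\{\pm y\ge0\},\qquad|\partial_su|+|\Delta_0u|\le C\delta Z.$$

We need the following observation.

$(*)$ *Suppose $v$ is defined for all $\tau\in\mathbb R$, $v/Z$ is bounded, and $|Lv|\le\eta Z$. Then $|v|\le5\eta Z$ and $|\partial_sv|\le C\eta$.*

To see this, compare $\pm v$ with $(5\eta+e^{-(\tau+T)/5}\sup|v/Z|)Z$ on $\{\tau\ge-T\}$ and let $T\to\infty$. The gradient bound is then an interior estimate.

Now let $(\sigma_1,u_1)$ and $(\sigma_2,u_2)$ be limits along two sequences. Let $L$ be the operator of the first, and put
$$N=\sup_{y,\tau}\big(|\sigma_1-\sigma_2|+|\partial_s(u_1-u_2)|\big)<\infty.$$
Then $|m_1-m_2|\le C\delta N$ and $|b_1-b_2|\le C\delta N\cos y$. Subtracting the equations gives
$$|L(u_1-u_2)|\le C\delta NZ,\qquad L(\sigma_1-\sigma_2)=(e^{-2\sigma_1}-e^{-2\sigma_2})(1+\Delta_0\sigma_2)+O(\delta N).$$
By $(*)$, $|\partial_s(u_1-u_2)|\le C\delta N$. In the second equation, the product on the right is $\sigma_1-\sigma_2$ times a function that is at most $-1$. The maximum principle, started from time $-T\to-\infty$, gives $|\sigma_1-\sigma_2|\le C\delta N$. Hence $N\le C\delta N$, and so $N=0$.

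A time translate of a limit is again a limit. So $(\sigma,u)$ depends neither on the sequence nor on $\tau$. In particular $m$ is constant, $\lambda=e^{-m\tau}$, and
$$\log\ell(\tau)=-(m+o(1))\tau. \tag{16}$$

Finally, apply $(*)$ to $v=u-\frac12(u_++u_-)-Dy/\pi$, which satisfies $Lv=-bD/\pi=O(\delta^3Z)$. This gives
$$q=\frac D\pi\cos y+O(\delta^3),\qquad m=\frac{D^2}{2\pi^2}+O(\delta^4)>0. \tag{17}$$

### Step 6. Conclusion

**Diameter.** The collar has $\hat h$-width $2\log(1/\ell)+O(1)$, and the two components of its complement have bounded diameter. By (16), $\operatorname{diam}g(\tau)$ is comparable to $\tau$. This proves part 1.

**The soliton.** Both $f$ and $|V|\,\partial_\tau\theta$ tend to zero. By Step 1, the three-dimensional flows on the universal cover, based over $\gamma_{\tau_i}$, converge to the flow starting from
$$\mathcal S=e^{2\sigma(y)}\sec^2y\,(dy^2+dx^2)+e^{2u(y)}dz^2.$$
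This metric is complete and has bounded curvature. In the gauge of (3), it evolves by the Lie derivative along $b\,\partial_y-mx\,\partial_x-z\,\partial_z$. Undoing the gauge gives
$$-2\,\mathrm{Ric}=\mathcal L_W\mathcal S+2\mathcal S,\qquad W=b\,\partial_y+\nabla u-mx\,\partial_x-z\,\partial_z. \tag{18}$$
So $\mathcal S$ is an expanding soliton.

**Inhomogeneity.** Let $e_1,e_2,e_3$ be the unit vectors along $\partial_y,\partial_x,\partial_z$, and let $\varpi=e_1(\log|\partial_x|)=\sin y+O(\delta^2)$. Then $\nabla^2u(e_2,e_2)=\varpi q$ and $\Delta_hu=bu_y=O(\delta^3)$. By (2) and (17), the Ricci eigenvalues in these three directions are, up to $O(\delta^2)$,
$$-1+\frac D{2\pi}\sin2y,\qquad-1-\frac D{2\pi}\sin2y,\qquad0.$$
The smallest eigenvalue takes different values at $y=0$ and $y=\pi/4$, so $\mathcal S$ is not locally homogeneous. At $y=\pi/4$ it is less than $-1$, which proves part 3.

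**The soliton is not gradient.** Suppose $\mathrm{Ric}+\nabla^2F+\mathcal S=0$. The identity $dR=2\,\mathrm{Ric}(\nabla F,\cdot)$ gives $\partial_xF=0$. At a zero of $\varpi$ the $x$-lines are geodesics, so $\mathrm{Ric}(e_2,e_2)=-1$ there. But at such a point (18) gives $\mathrm{Ric}(e_2,e_2)=-1+m$, a contradiction.

**A fixed base point.** For $p\in M$, let $s(p,\tau)$ be the signed $\hat h(\tau)$-distance from $\gamma_\tau$ to the image of $p$ in $\Sigma$, after all the changes of gauge.

In the limit, points move along $W$. The $s$-component of $W$ is $O(\delta)$ and tends to $\pm m$ as $s\to\pm\infty$. So there are $R>1$ and $\tau_1$ such that, for $\tau\ge\tau_1$:

- if $|s(p,\tau)|\le R$, then $|s(p,\tau+1)-s(p,\tau)|<1$;
- if $|s(p,\tau)|=R$, then $|s(p,\tau+1)|>R$.

Let $U_\pm$ be the set of $p$ for which the sequence $s(p,\tau_1+n)$, $n\ge0$, has a term outside $[-R,R]$, and the first such term has sign $\pm$. These sets are disjoint, and nonempty if $\tau_1$ is large. The two properties above show that they are open.

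Since $M$ is connected, some $p$ lies in neither set. This point stays at bounded distance from the torus over $\gamma_\tau$, which proves part 2. $\blacksquare$

## 4. Proof of Theorem B

### Bamler's structure theorem

We use [Ba, Corollary 1.2 and Theorem 1.4] in the following form. Let $M$ be orientable. The curvature of $g(\tau)$ is uniformly bounded, and hence so is each of its derivatives. One of three cases holds.

**(i)** $M$ is hyperbolic and $g(\tau)$ converges.

**(ii)** $M$ has type $\mathbb R^3$, Nil or Sol. On a finite cover, at each large time, either the diameter is $o(1)$, or the metric is $o(1)$-close in every $C^j$ to a locally $T^2$-invariant metric on a torus bundle with fibres of diameter $o(1)$.

**(iii)** There is a constant $A_0$ with the following property. For each $\mu>0$ there is $B_\mu$ such that, for all large $\tau$, there are a metric $g'$ that is $\mu$-close to $g(\tau)$ in $C^{[1/\mu]}$ and a decomposition of $M$ into the following parts.

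- *Tubes* of diameter greater than $1/\mu$. Each tube, or a double cover of it, is $T^2\times I$. There $g'$ is $T^2$-invariant, and the orbits have diameter less than $\mu$ and second fundamental form at most $B_\mu$.
- At most $B_\mu$ *other pieces*, each of diameter at most $B_\mu$. Each is close to a truncated hyperbolic manifold or is a Seifert piece.

On a Seifert piece, $g'$ is locally circle-invariant and $o(1)$-close to $g(\tau)$, and the fibres have diameter $o(1)$. The geodesic curvature of the fibres and the curvature of the base are bounded by $B_\mu$. The bases have total area at most $A_0$.

### The limit flow

If $\dim X=2$, we are in case (iii). By Lott's compactness theorem [L1, §5], a subsequence of the flows $g(\tau_i+\cdot)$ converges to a solution of (1) on an étale groupoid, defined for all $\tau\in\mathbb R$.

Concretely, the flows on local covers converge smoothly. The local deck transformations converge to a closed pseudogroup of isometries with orbit space $X$, whose Lie algebra is a locally constant sheaf of Killing fields. The generic orbits are curves, and pointwise parallel Killing fields are proportional. So the sheaf is locally spanned by one field $V$.

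**Lemma 1.** *At all times $|\nabla V|\le C|V|$, and the orbit space has area at most $A_0$.*

*Proof.* Different time slices are bi-Lipschitz, so the orbit space is two-dimensional at every time. It suffices to argue at time $0$, with constants depending only on the original flow.

Fix a small $\mu$. A point of the limit either is a limit of points in tubes, or has a neighbourhood approximated inside a single Seifert piece. Hyperbolic pieces do not occur, since they are not collapsed.

On a unit slab of a tube, write $g'=ds^2+G_{ab}(s)dx^adx^b$, with $G$ equal to the identity at one point. The coframe $ds,dx^1,dx^2$ has bounded derivatives and is defined on the slab itself, not only on its cover. So it subconverges to a coframe preserved by $V$. The equations $\mathcal L_V\omega=0$ for the members $\omega$ of this coframe give $|\nabla V|\le C|V|$.

On a Seifert piece, the generator $V_i$ of the circle action satisfies $|\nabla V_i|\le C|V_i|$, by the bounds in (iii) and O'Neill's formula. After normalization, $V_i$ subconverges to a nowhere vanishing Killing field whose orbits project to points of $X$. This field is a constant multiple of $V$.

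This proves the first assertion. In particular $V$ has no zeros, so $X$ is a complete orbifold.

Now fix a compact subset of $X$. The balls of radius $\frac14$ centred within distance $2$ of it are at a definite Gromov–Hausdorff distance from all intervals. So if $\mu$ is small enough and $i$ is large, the corresponding region of $M$ misses the tubes and lies in the Seifert pieces. There the bases converge to $X$ with bounded curvature and without collapse. Their areas therefore converge [BGP], and the subset has area at most $A_0$. $\square$

By (R), the limit gives a solution of (3) to which the next proposition applies. The function $u$ is defined locally up to a constant, and $f$ up to sign. This does not affect any of the integrals below.

**Proposition 2.** *Consider a solution of (3), defined for all $\tau\in\mathbb R$ on a complete two-dimensional orbifold. Suppose that $K$, $du$, $f$ and each of their derivatives are uniformly bounded, and that the area satisfies $A(\tau)\le A_0$. Then $du=0$, $f=0$ and $K=-1$.*

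*Proof.* Completeness and finite area justify integration by parts for bounded quantities. In particular $\Lambda=-\int K\,dA$ is constant, because $\partial_\tau(K\,dA)$ is a divergence. Put $B=\int f^2dA$.

*The entropy.* Consider densities $\rho=e^{-\psi}$ with $\psi$ and all its derivatives bounded. We do not normalize the mass $\mathfrak m=\int\rho$. Define
$$\mathcal F=\int\big(|d\psi|^2+2K-|du|^2-\tfrac12f^2\big)\rho,\qquad\mathcal W=\tfrac12\mathcal F+\int\rho\log\rho,\qquad P=\tfrac12\int f^2\rho.$$
Solve $\partial_\tau(\rho\,dA)=-\Delta\rho\,dA$ backwards in time. This preserves both the class of densities and the mass. Put
$$T=(K-\tfrac12f^2)h-du\otimes du+\nabla^2\psi,\qquad\text{so that}\qquad\int(\operatorname{tr}T)\rho=\mathcal F-P.$$
Lott's formula [L2, §4.2], in our normalization, reads
$$\mathcal F'=2\mathcal F+\int\Big(2|T|^2+2\big(\Delta u-\langle du,d\psi\rangle-\tfrac12f^2\big)^2+|df+f\,d(u-\psi)|^2\Big)\rho.$$
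It follows by pulling (3) back by the flow of $-\nabla\psi$, which fixes $\rho\,dA$, and taking the first variation of $\mathcal F$ in $h$, $u$ and $\theta$.

By (4), $(\int\rho\log\rho)'=\mathcal F-P+2\mathfrak m$. Since $2|T|^2\ge(\operatorname{tr}T)^2$, we obtain
$$\mathcal F'\ge2\mathcal F+\frac{(\mathcal F-P)^2}{\mathfrak m},\qquad\mathcal W'\ge\tfrac12\int(\operatorname{tr}T+2)^2\rho+P\ge P. \tag{19}$$

Whenever $\mathcal F<-2\mathfrak m$, the first inequality gives $\mathcal F'\ge\mathcal F(\mathcal F+2\mathfrak m)/\mathfrak m$. This would drive $\mathcal F$ to $-\infty$ backwards in time, contradicting $\mathcal F\ge-C\mathfrak m$. Hence $\mathcal F\ge-2\mathfrak m$, and
$$\mathcal W\ge\int(\rho\log\rho-\rho)\ge-A(\tau).$$
Therefore $\omega(\tau)=\inf_\rho\mathcal W$ is nondecreasing and satisfies $\omega(\tau)\ge-A(\tau)\ge-A_0$.

*The twist is integrable in the past.* Write $\rho=v^2$. The integrand of $\mathcal W$ is $2|dv|^2+(a+\log v^2)v^2$, where $a$ is a uniformly bounded function. The second term is decreasing in $v$ on some fixed interval $(0,c]$.

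Choose a smooth function $\chi\ge c/2$ with $0\le\chi'\le1$ and $\chi(v)=v$ for $v\ge c$. Replacing $v$ by $\chi(v)$ does not increase $\mathcal W$. So $\omega(\tau)$ can be computed using only densities $\rho\ge c^2/4$.

By the maximum principle, such densities stay uniformly positive for one unit of backward time. Then (19) gives $\omega(\tau)-\omega(\tau-1)\ge c'\int_{\tau-1}^\tau B$. Since $\omega$ is bounded below,
$$\int_{-\infty}^0B\,d\tau<\infty.$$

*Rigidity.* By (6), $E'\le-E^2/A_0+CB$. Since $E$ is bounded, $\int_{-\infty}^0E^2\,d\tau<\infty$. By (4),
$$A'=2\Lambda-2A+E+B.$$
Averaging this over long intervals $[-n,0]$ shows that $\liminf_{\tau\to-\infty}A\le\Lambda$. By monotonicity, $\omega(\tau)\ge-\Lambda$ for every $\tau$.

On the other hand, the density $\rho=1$ gives
$$\omega(\tau)\le\mathcal W(1)=-\Lambda-\tfrac12E-\tfrac14B.$$
So $E=B=0$, and $\rho=1$ is a minimizer. Its Euler–Lagrange equation is $K+1=0$. $\square$

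Theorem B follows. $\blacksquare$

## 5. Proof of Theorem C

We may pass to a finite cover. So we assume that $M$ is orientable and, in case (ii), that $M$ is the cover mentioned there.

### Neck points

Call $(p,\tau)$ a *$\mu$-neck point* if $\tau\ge1/\mu$ and the following holds. A neighbourhood of $B_\tau(p,1/\mu)$, or a double cover of it, is a product $T^2\times I$. This product carries an invariant metric that is $\mu$-close to $g(\tau)$ in $C^{[1/\mu]}$ and has orbits of diameter at most $\mu$. We call the product a *chart*.

For an invariant metric $ds^2+G_{ab}(s)dx^adx^b$, let $\nu=\partial_s$ and let $S$ be the shape operator of the orbits. Put
$$H=\operatorname{tr}S,\qquad\mathsf e=|S|^2,\qquad\mathsf d=\max\{1/|\xi|:\ 0\ne\xi\in H^1(T^2;\mathbb Z)\}.$$
The number $\mathsf d$ is comparable to the diameter of the orbit. Away from the ends of the chart, the Riccati equation bounds $S$ and its derivatives independently of $\mu$.

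On a ball of bounded radius, every element of $T^2$ is therefore the time-one map of a Killing field of size $O(\mathsf d)$ in $C^j$. This has the following consequence.

**(Av)** A tensor that is bounded in $C^{j+1}$ differs from its $T^2$-average by $O(\mathsf d)$ in $C^j$.

Apply (Av) to $g(\tau')$, with $|\tau'-\tau|$ bounded. The averaged metrics are $O(\mathsf d)$-close to $g(\tau')$ and solve (1) up to $O(\mathsf d)$. From now on we compute $S$, $H$, $\mathsf e$ and $\mathsf d$ using these averaged metrics.

These quantities barely depend on the chart. Indeed, apply (Av) in one chart to the coordinate $s$ of a second chart, and to its closed forms $\xi$, scaled to have unit length at the point considered. The average of $s$ is constant on the orbits of the first chart. The average of $\xi$ is an invariant closed form in the same cohomology class. So the two values of $\mathsf e$ agree up to $O(\mathsf d)$, as do the two values of $H\nu$. The two values of $\mathsf d$ agree up to a factor $1+O(\mathsf d)$. We fix one chart for each neck point.

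Averaging also shows that, if $\mu'$ is small enough in terms of $\mu$, a $\mu'$-neck point $(p,\tau)$ gives $\mu$-neck points $(p,\tau')$ for $|\tau'-\tau|\le1$. Bamler's theorem therefore implies:

**(Cov)** For each $\mu$ there is $N$ such that the following holds for large $\tau$. The set of $p$ for which $(p,\tau')$ fails to be a $\mu$-neck point for some $\tau'\in[\tau-1,\tau]$ is covered by $N$ sets of $g(\tau)$-diameter at most $N$.

For an exactly invariant solution of (1) we have
$$\mathrm{Ric}(\nu,\nu)=-H_s-\mathsf e,\qquad\tfrac12G^{-1}\partial_\tau G=\nabla_\nu S+HS-1,\qquad\partial_\tau\log ds=H_s+\mathsf e-1.$$
Fix a covector $\xi$ and put $w=-\log|\xi|$. Take an orthonormal frame of the orbit whose first vector is parallel to $\xi^\sharp$. Differentiating $S=\frac12G^{-1}G_s$ and $w$ gives
$$(\partial_\tau-\Delta)\mathsf e=-2|\nabla_\nu S|^2+2\mathsf e(1-\mathsf e), \tag{20}$$
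$$(\partial_\tau-\Delta)w=2S_{12}^2-1,\qquad w_{ss}=(\nabla_\nu S)_{11}-2S_{12}^2. \tag{21}$$
Equation (20) is the energy identity used in [LS, §3]. For the averaged metrics, (20) and (21) hold up to $O(\mathsf d)$.

Define $F=\max\{\mathsf e-1,\sqrt{\mathsf d}\}$ at $\mu$-neck points and $F=1$ elsewhere. Let $\mathcal P(p,\tau)=B_\tau(p,1)\times[\tau-1,\tau]$.

**Lemma 3.** *The supremum of $F$ over the $\mu$-neck points tends to $0$ as $\mu\to0$. There is $\alpha<1$ such that, for all small $\mu$ and every $\mu$-neck point,*
$$F(p,\tau)<\alpha\sup_{\mathcal P(p,\tau)}F.$$

*Proof.* Take any sequence of $\mu_i$-neck points with $\mu_i\to0$. The universal covers of their charts subconverge to a complete $\mathbb R^2$-invariant solution of (1), defined for all time and with $S$ bounded. By (20) and the maximum principle, $\mathsf e\le1$ on this limit. This proves the first assertion. It also lets us assume that $\mathcal P=\mathcal P(p,\tau)$ consists of neck points, since otherwise $\sup_{\mathcal P}F=1$.

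By (20), $(\partial_\tau-\Delta+2)(\mathsf e-1)\le C\mathsf d$. Let $\varphi\ge0$ be a cutoff with bounded derivatives that equals $1$ at $(p,\tau)$ and vanishes on the parabolic boundary of $\mathcal P$. For a small fixed $c>0$, the function $1-c\varphi$ is a supersolution of $\partial_\tau-\Delta+2$. Hence
$$\mathsf e(p,\tau)-1\le(1-c)\sup_{\mathcal P}F+C\mathsf d\le(1-\tfrac c2)\sup_{\mathcal P}F.$$

It remains to show that $\mathsf d(p,\tau)\le\alpha'\sup_{\mathcal P}\mathsf d$ for a fixed $\alpha'<1$. If this fails, there is a sequence with $\mu_i\to0$ and $\sup_{\mathcal P}\mathsf d\le(1+o(1))\,\mathsf d(p,\tau)$. Choose $\xi$ realizing $\mathsf d(p,\tau)$, and note that $w\le\log\mathsf d$ throughout the chart.

In the limit, $w-w(p,\tau)$ attains its maximum over $\mathcal P$ at $(p,\tau)$. Since $2S_{12}^2\le\mathsf e\le1$, it is a subsolution of the heat equation by (21). By the strong maximum principle it is constant on $\mathcal P$. Thus $2S_{12}^2=\mathsf e=1$ on $\mathcal P$, and (20) gives $\nabla_\nu S=0$. But then (21) gives $w_{ss}=-1$, a contradiction. $\square$

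### Growth of distances

Let $\Gamma$ be a unit-speed minimizing geodesic at a large time $\tau$. Divide it into unit segments $I$ and one shorter remainder.

Suppose a segment $I$ consists of neck points. Since $\Gamma$ is minimizing and the orbits have diameter $O(\mathsf d)$, the coordinate $s$ changes by at least $1-O(\mathsf d)$ along $I$. Orienting $\nu$ along $\Gamma$, we get $\int_I|\Gamma'-\nu|^2=O(\mathsf d)$. Therefore
$$\int_I\big(-\mathrm{Ric}(\Gamma',\Gamma')-1\big)=[H]_{\partial I}+\int_I(\mathsf e-1)+O(\sqrt{\mathsf d})\le[H]_{\partial I}+C\sup_IF.$$
The boundary terms of adjacent such segments cancel up to $O(\mathsf d)$. Every other segment has $\sup_IF=1$ and contributes a bounded amount, including the boundary terms next to it. So the distance between the endpoints of $\Gamma$ satisfies
$$\frac{d^+}{d\tau}\operatorname{dist}\le C+C\sum_I\sup_IF, \tag{22}$$
with $C$ independent of $\mu$.

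By (Cov), only boundedly many segments contain a point that is not a neck point. Lemma 3 and (22) then give
$$\frac{d^+}{d\tau}\operatorname{dist}\le C_\mu+\eta\operatorname{dist}\qquad\text{for }\tau\ge\tau_*, \tag{23}$$
where $\eta>0$ can be made arbitrarily small by decreasing $\mu$. Fix $\mu$ so that $\alpha e^\eta<1$. From now on constants may depend on $\mu$. By (23), $\operatorname{diam}g(\tau)\le Ce^{\eta\tau}$.

Suppose $F(p,\tau)\ge\alpha^n$ with $n\le\tau-\tau_*$. By Lemma 3, from any neck point we can pass to a point of its neighbourhood $\mathcal P$ where $F$ is larger by a factor exceeding $1/\alpha$. Since $F\le1$, within $n$ steps we reach a point that is not a neck point. Each step has length at most $1$ at some time in $[\tau-n,\tau]$.

By (23) and (Cov), the set $\{F(\cdot,\tau)\ge\alpha^n\}$ is therefore covered by $C(n+1)$ sets of $g(\tau)$-diameter at most $C(n+1)e^{\eta n}$. Since $\Gamma$ is minimizing, this set meets at most $C(n+1)^2e^{\eta n}$ of its segments. Hence
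$$\sum_I\sup_IF\le C\sum_{n\ge0}(n+1)^2(\alpha e^\eta)^n+C\alpha^{\tau-\tau_*}\big(1+\operatorname{diam}g(\tau)\big)\le C.$$

Now (22) gives $\operatorname{diam}g(\tau)\le C\tau$ for large $\tau$. Equivalently, $\operatorname{diam}G(t)\le C\sqrt t\log t$. $\blacksquare$
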